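\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\A{\mathbb A}
\def\n{\mathfrak n}\def\f{\mathfrak f}\def\kk{\mathbf k}\def\e{\varepsilon}
\def\X{\mathcal X}\def\Y{\mathcal Y}\def\G{\mathcal G}\def\M{\mathcal M}
\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Car}{Car}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title{Watkins' conjecture over global function fields}
\author{Claude}
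\date{Autonomous unpublished manuscript}
\begin{abstract}
Watkins' conjecture bounds the rank of an elliptic curve by the $2$-adic valuation of its modular degree. We prove its analogue for Drinfeld modular parametrizations over every global function field: for all levels in characteristic $2$, and for all levels other than one in odd characteristic. In particular, it holds over $\F_q(T)$ for every $q$. The exception is necessary. In every characteristic $p\geq5$ we construct a curve of level one with positive rank and odd modular degree.
\end{abstract}
\maketitle

\section{Introduction}
On the basis of his computations, Watkins \cite{Wa} conjectured that the modular degree of an elliptic curve of rank $r$ over $\Q$ is divisible by $2^r$. For partial results see \cite{Du,DK,EP,KS}.

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, where $q=p^f$, and let $K=\F_q(C)$. Fix a place $\infty$, let $A$ be the ring of functions regular away from $\infty$, and put $h=\#\operatorname{Pic}(A)$. We call an elliptic curve $E/K$ \emph{modular} if it has split multiplicative reduction at $\infty$. Its conductor is then $N=\n\infty$, and there are non-constant $K$-morphisms from the Drinfeld modular curve $X_0(\n)$ to $E$ \cite{Dr,GR}. Their least degree is the modular degree $m_E$.

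Caro \cite{Caro} studied the inequality $\rk E(K)\leq\nu_2(m_E)$ for $K=\F_q(T)$ and $p>3$. Using Atkin--Lehner involutions, he proved it for semi-stable curves after a constant field extension that splits $\n$. He also treated certain quadratic twists and a family of Ulmer. We remove the constant extension, the semi-stability, and the restrictions on $K$ and $p$.

\begin{theorem}\label{main}
Let $E$ be a modular elliptic curve of conductor $\n\infty$ over a global function field $K$ of characteristic $p$. If $p$ is odd, assume that $\n\neq(1)$. Then
\[\rk E(K)\leq\nu_2(m_E).\]
Moreover, $\rk E(K)\leq\nu_2(m_E/h)$, except possibly when $p$ is odd, $E(K)[2]\neq0$, and $\n$ is square-free with at most two prime factors.
\end{theorem}

Here $m_E/h$ is the degree on one geometric component of $X_0(\n)$. Over $\F_q(T)$, with its usual place $\infty$, one always has $\deg\n\geq3$.

\begin{corollary}
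Watkins' conjecture holds for every modular elliptic curve over $\F_q(T)$, for every prime power $q$.
\end{corollary}

Level one does occur over other function fields, and there the conjecture is false.

\begin{theorem}\label{counter}
Let $q\equiv1\pmod{24}$. There are a curve $C/\F_q$ of genus $2$, a point $\infty\in C(\F_q)$ and a modular elliptic curve $E/K$ with $\n=(1)$, such that $\rk E(K)\geq1$ and $m_E$ is odd.
\end{theorem}

We start from the formula for the modular degree in terms of the symmetric square $L$-function, as in Papikian \cite{Pap} and P\'al \cite{Pal}. For odd $p$ we map rational points to the Selmer group of the symmetric square. This idea is due to Dummigan \cite{Du}, who used it over $\Q$ under a $2$-adic $R=\mathbb T$ hypothesis.

For $p=2$ the problem is $p$-adic, and the $L$-value can have a large denominator. We estimate it with an integral de Rham complex for Kloosterman sums. We then show that the first Fourier coefficient of the parametrization absorbs the denominator, by constructing $\Z_2$-extensions with small Selmer groups.

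\section{Preliminaries}
We write $\nu=\nu_2$, $r=\rk E(K)$, $n_v(E)=-\ord_vj(E)$ and $|v|=q^{\deg v}$. The length of a finite $2$-group $G$ is $\len G=\nu(\#G)$. For a field $F$ we abbreviate $F^\times/F^{\times2}$ to $F^\times/2$.

\subsection{Drinfeld Modular Curves}
Fix a parametrization $\pi\colon X_0(\n)\to E$. The $h$ geometric components of $X_0(\n)$ are conjugate over $K$, so $\pi$ has the same degree $m$ on each, and $\deg\pi=hm$. Each component is a compactified quotient $\Gamma\backslash\Omega$ of the Drinfeld half plane. By Tate's uniformization, $\pi$ lifts to a holomorphic map $u\colon\Omega\to\mathbb G_m$.

The slopes of $\ord u$ along the oriented edges of the Bruhat--Tits tree, taken on all components, give an integer-valued cusp form $\varphi$ on $PGL_2(K)\backslash PGL_2(\A)/K_0(N)$ \cite{GR}. By Drinfeld's reciprocity law and multiplicity one, $\varphi$ is $c$ times the normalized newform of $E$. The newform takes values in $\Z[1/p]$ and attains the value $-1$ \cite[\S2]{Pal}. In particular, $c$ is a non-zero integer.

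\subsection{$L$-functions}
Let $L(T)=\prod_vP_v(T)^{-1}$ be the $L$-function of $\operatorname{Sym}^2H^1(E)$, and let $N'$ be its conductor. It is an integral polynomial of degree $\deg N'+6g-6$, whose reciprocal roots have absolute value $q^{3/2}$ \cite{De}. Hence
\begin{equation}\label{fe}
L(q^{-1})=\pm q^{\deg N'/2+3g-3}L(q^{-2})\neq0.
\end{equation}
Let $L^*(T)$ be the same product with the additive places omitted.

\subsection{Modular Degree}
The next two lemmas are versions of formulas in \cite{Pap,Pal}. We include proofs because we need exact constants and arbitrary conductors.

\begin{lemma}\label{degree}
We have $m\,n_\infty(E)=c^2q^{\deg N+2g-2}L^*(q^{-2})$.
\end{lemma}
\begin{proof}
The function $\ord u$ maps the quotient of the tree by $\Gamma$ to a circle of length $n_\infty$. An edge $e$, with stabilizer of order $w(e)$ in $\Gamma/\F_q^\times$, covers an arc of length $|\varphi(e)|$ with degree $|\varphi(e)|/w(e)$. Summing over oriented edges and averaging over components gives $2mn_\infty=\int\varphi^2$, where $K_0(N)$ has volume $1$.

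Let $B$ be the Borel subgroup. Let $\mathcal E(s)$ be the Eisenstein series of the standard section supported on $B(\A)K_0(N)$. Unfolding gives
\[\int\varphi^2\mathcal E(s)=c^2q^{(g-1)(2s-1)}L^*(q^{-s-1})\frac{\zeta_K(s)}{\zeta_K(2s)}\prod_{v\mid N}(1+|v|^{-s})^{-1}.\]
At level one the constant term is $|y|^s+q^{1-g}\zeta_K(2s-1)\zeta_K(2s)^{-1}|y|^{1-s}$. So the residue of $\mathcal E$ at $s=1$ is $q^{1-g}\res_{s=1}\zeta_K/(2\zeta_K(2))$, divided by the index $q^{\deg N}\prod_{v\mid N}(1+|v|^{-1})$. Now compare residues.
\end{proof}

\begin{lemma}\label{symbols}
Let $\chi$ be an id\`ele class character of finite order, with conductor $\f\neq(1)$ prime to $N$ and Gauss sum $\tau(\chi)$. Then $c\,\tau(\chi)L(E,\chi,1)$ is an algebraic integer. It is divisible by $n_\infty(E)$ if $\chi$ is trivial on $K_\infty^\times$.
\end{lemma}
\begin{proof}
Let $x\in\A$ be supported on $\f$, with polar divisor $\f$. By the Fourier expansion, the number in question is a root of unity times the finite sum
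\[\sum_y\varphi\begin{pmatrix}y&yx\\0&1\end{pmatrix}\chi(y),\]
where $y$ runs over id\`ele classes modulo the units congruent to $1$ modulo $\f$. This proves the first claim.

Suppose that $\chi_\infty=1$. The sum over $y_\infty$ is the variation of $\ord u$ along a geodesic joining two cusps. Modulo $n_\infty$ it depends only on these cusps. Multiplying $y$ by a unit id\`ele does not change them, and $\chi$ is non-trivial on unit id\`eles. So the total is divisible by $n_\infty$.
\end{proof}

\section{Watkins' Conjecture in Odd Characteristic}
Let $p$ be odd. Among the curves related to $E$ by isogenies of $2$-power degree, choose $E'$ with $\nu(n_\infty)$ maximal. This is possible because their $j$-invariants have the same degree. In this section $n_v=n_v(E')$. Lemma \ref{degree} gives
\begin{equation}\label{odd1}
\nu(m)\geq\nu(L^*(q^{-2}))-\nu(n_\infty).
\end{equation}
At a multiplicative place $v$, let $w_v$ generate the Tate line in $T_2E'$. By maximality, $w_\infty\bmod2$ is not $K$-rational. Thus $t=\dim E'(K)[2]$ is $0$ or $1$.

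Let $M$ be the tensor product of $\Q_2/\Z_2$ with the module of $\Z_2(1)$-valued quadratic forms on $T_2E'$. At a multiplicative place we use coordinates $x,y$ in which $w_v=(1,0)$. A generator of tame inertia acts by $x\mapsto x+n_vy$. The multiples of $y^2$ form a submodule $\mu\cong\mu_{2^\infty}$, and $xy$ is fixed modulo $y^2$. We use three facts.
\begin{enumerate}
\item[(a)] A class in $H^1(K_v,M)$ is unramified if its $x^2$-coefficient vanishes on inertia, since that coefficient gives the inertia coinvariants of $M$.
\item[(b)] The map $H^1(K_v,\mu)\to H^1(K_v,M)$ is zero, since its source is divisible and its target is finite.
\item[(c)] $M[2]$ is the space of $\F_2$-valued functions on the three points of order $2$. The $x^2$-coefficient is the value at $w_v$, and the $xy$-coefficient is the sum of the values. The Weil pairing identifies $E'[2]$ with the functions of sum zero.
\end{enumerate}

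Let $U\subset C$ be the complement of the additive places. Let $\M$ be the sheaf on $U$ with generic stalk $M$, with stalk $M^{I_v}$ at $v\neq\infty$, and with stalk $\mu$ at $\infty$. By maximality, $H^0(U,\M)=0$. Grothendieck's trace formula and Artin--Verdier duality give
\begin{equation}\label{odd2}
\nu(L^*(q^{-2}))=\len H^1(U,\M)-\len Z,\qquad Z=H^2(U,\M)^\vee.
\end{equation}
By the same duality, $Z=0$ if $U\neq C$. If $U=C$, then $Z$ consists of the Galois-invariant symmetric tensors on $T_2E'$, with coefficients in $\Q_2/\Z_2$, which lie in $(w_v\otimes w_v)\otimes\Q_2/\Z_2$ for every $v\mid\n$.

We use an extended Selmer group in the sense of \cite{Ne}. Let $\widetilde H$ be the group of $M$-torsors over $K$, unramified on $U-\{\infty\}$, equipped with a reduction to $\mu$ over $K_\infty$. The kernel of
\[\widetilde H\longrightarrow H^1(K_\infty,\mu)=\Q_2/\Z_2\]
is $H^1(U,\M)$. The multiples of $xy$ define reductions of the trivial torsor, hence a map $\Q_2/\Z_2\to\widetilde H$. Let $D$ be its image. The composite of the two maps is multiplication by $\pm n_\infty$.

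\begin{lemma}\label{odd3}
We have $\nu(m)\geq\len(\widetilde H/D)-t-\len Z$.
\end{lemma}
\begin{proof}
An element of the kernel of $\Q_2/\Z_2\to D$ comes from an invariant form vanishing at $w_\infty$. Choose a Galois element $\gamma$ such that $w_\infty,\gamma w_\infty$ is a basis. In this basis the form is $\beta xy$. Invariance under $\gamma$ gives $2\beta=0$ and $\beta\Tr\gamma=0$. If $t=0$, we may take $\Tr\gamma$ odd. So the kernel has length at most $t$, and
\[\len H^1(U,\M)\geq\nu(n_\infty)-t+\len(\widetilde H/D).\]
Now use \eqref{odd1} and \eqref{odd2}.
\end{proof}

\begin{lemma}\label{odd4}
We have $\dim\widetilde H[2]\geq r+1+t$. Hence $\len(\widetilde H/D)\geq r+t$.
\end{lemma}
\begin{proof}
Since $H^0(U,\M)=0$, distinct $M[2]$-torsors with a reduction to $\mu_2$ at $\infty$ remain distinct when extended to $M$. Let $\widetilde E$ be the group of points of $E'(K)$ equipped with a Tate parameter in $K_\infty^\times$. It has rank $r+1$. Kummer theory, (a) and (c) give an injection $\widetilde E/2\widetilde E\to\widetilde H$.

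If $t=1$, write $E'\colon Y^2=X(X^2+aX+b)$ and $\Delta_0=a^2-4b$. By (c),
\[H^1(K,M[2])=K^\times/2\times K(\sqrt{\Delta_0})^\times/2.\]
Consider $z=(-1,\sqrt{\Delta_0})$. It is unramified at good places. At multiplicative places (a) applies, because $\Delta_0$ is a unit in a minimal model unless $w_v\equiv(0,0)$.

At $\infty$ the reduction is $Y^2=X^2(X+a)$, so $a$ is a square there. Choose the sign of $\sqrt{\Delta_0}$ so that it is a square at the place corresponding to $w_\infty$. Then $z_\infty$ is the image of $-1\in H^1(K_\infty,\mu_2)$, so $z$ lifts to $\widetilde H$. Its norm $\Delta_0$ is not a square, so $z$ is independent of the Kummer classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for odd $p$]
The lemmas give $\nu(m)\geq r-\len Z$, so assume $Z\neq0$. Then $E$ is semi-stable. The $w_v$ with $v\mid\n$ all reduce modulo $2$ to one rational point $w$, so $t=1$.

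There are two cyclic subgroups of order $4$ containing $w$. If one is Galois-stable, so is the other. In that case each is generated by some $w_v$ with $v\mid\n$, because the associated maps $C\to X_0(4)$ are surjective. Hence $Z$ has no element of order $4$. Being cyclic, it has length $1$. It remains to gain one factor of $2$.

\emph{Case 1: $\n$ has at least three prime factors, or it has two and these subgroups are not stable.} Choose $v_1\mid\n$ such that the $w_v$ with $v\mid\n$, $v\neq v_1$, do not all generate one stable subgroup of order $4$. Define $\M_1\subset\M$ by requiring the $x^2$-coefficient at $v_1$ to be killed by $n_{v_1}$. The quotient is $\Z/2$, supported at $v_1$. The dual of $H^2(C,\M_1)$ satisfies the conditions defining $Z$ away from $v_1$, so it equals $Z$. Therefore the local map $\lambda\colon\widetilde H\to H^1(v_1,\Z/2)$ is surjective.

We claim that $\lambda$ kills $D$ and the classes of Lemma \ref{odd4}. This is clear for $D$. If $n_{v_1}$ is odd, the Kummer classes come locally from $\mu_2$, and (b) applies. If $n_{v_1}$ is even, we make them trivial on inertia using the coboundary of a multiple of $xy$. Their $x^2$-coefficient is then still killed by $2$. Finally, $z$ has the same $x^2$- and $xy$-coefficients at $v_1$ as the coboundary of $x^2/4$, namely the quadratic characters of $-1$ and $\Delta_0$. So $z$ is locally trivial by (b). This proves the claim. Thus $\len(\widetilde H/D)\geq r+t+1$ and $\nu(m)\geq r$.

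\emph{Case 2: the remaining curves.} If $h$ is even, then $\nu(hm)\geq r$. So let $h$ be odd. Then $\deg\infty$ is odd. The ideal $(b)$ of $A$ is a fourth power, so we may scale to get $b\in\F_q^\times$.

Let $\omega\leq2$ be the number of primes of $\n$. In the descent by $2$-isogeny, one image lies in $\F_q^\times/2$. The other consists of classes supported on $\n$ which are squares at $\infty$. Hence $r\leq\omega-1$, with equality only if all $v\mid\n$ have even degree.

So we may assume that $r=1$, $\omega=2$ and both degrees are even. The subgroups of order $4$ are stable, so $b$ is a square. The nodes at the two primes lie at $X=\pm\sqrt b\in\F_q$, so both reductions are split. Hence the Fricke involution fixes $\varphi$.

Choose an ideal $\mathfrak a$ with $\n\mathfrak a^2=(\xi)$, where $\xi$ is not a square in $K_\infty$. On the component attached to the order $\left(\begin{smallmatrix}A&\mathfrak a^{-1}\\ \n\mathfrak a&A\end{smallmatrix}\right)$, the involution is $\gamma=\left(\begin{smallmatrix}0&1\\ \xi&0\end{smallmatrix}\right)$. The function $(u\circ\gamma)/u$ has no slopes, so it is constant. It equals $1$ at the fixed point $\xi^{-1/2}\in\Omega$. Thus $\pi$ factors through the involution, and $m$ is even.
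\end{proof}

\section{Watkins' Conjecture in Characteristic Two}
\subsection{Descent}
Let $q=2^f$. Then $E$ is one of the Frobenius twists $E_i=E_0^{(2^i)}$ of a curve
\[E_0\colon y^2+xy=x^3+ax^2+b,\qquad\theta:=db/b\neq0.\]
Let $s_v(E_i)$ be the valuation of $a_1$ in a minimal Weierstrass equation at $v$, and put $d_i=\sum s_v(E_i)\deg v$. This is the degree of the Hodge bundle. Write $s_v=s_v(E_0)$, $d=d_0$ and $f_v=f\deg v$. The set $S=\{v:s_v>0\}$ consists of the supersingular and the additive places. The minimal discriminant of $E_i$ has valuation $12s_v(E_i)+2^i\ord_vb$.

The Verschiebung $V\colon E_{i+1}\to E_i$ preserves $dx/x$. So its derivative on N\'eron models has valuation $s_v(E_{i+1})-s_v(E_i)\geq0$. Let $\kappa$ be the largest $i$ with $d_i=d$.

We recall some facts from \cite{Kr,Vo}. Let $F/K$ be finite and separable, and let $w$ be a place of $F$. The descents by the Frobenius $\Fr\colon E_i\to E_{i+1}$ and by $V$ have local images in $F_w^\times/2$ and $H^1(F_w,\Z/2)$. These are exact annihilators for the Artin--Schreier symbol $[\delta,u)_w$. At good ordinary places they are the units and the unramified classes. At multiplicative places the $V$-image is unramified, and it is zero in the split case. Let $\Phi_w$ denote the group of rational components. Comparing Haar measures shows that the $V$-image has dimension
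\begin{equation}\label{haar}
1+\nu(|w|)\bigl(s_w(E_{i+1})-s_w(E_i)\bigr)+\nu\bigl(\#\Phi_w(E_i)/\#\Phi_w(E_{i+1})\bigr).
\end{equation}

The group scheme $E_0[2]$ is the extension of $\Z/2$ by $\mu_2$ with class $b$. With $\Car$ the Cartier operator, its flat cohomology is
\begin{equation}\label{flat}
H^1(F,E_0[2])=\bigl((F_s^\times/2)/\langle b\rangle\bigr)^{\Gal(F_s/F)}
=\frac{\{(\delta,\eta)\in F\times\Omega^1_F:(1-\Car)\eta=\delta\theta\}}{\{(z^2+z,z^2\theta):z\in F\}}.
\end{equation}
Here $\xi\in F_s^\times$ corresponds to $(\delta,\eta)$ if $d\xi/\xi=\eta+z^2\theta$ with $z^2+z=\delta$. For the class of a point $(x,y)$, the Artin--Schreier class of $\delta$ is its $V$-descent class $x+a\equiv b/x^2$.

\subsection{The First Fourier Coefficient}
The first bound below corresponds to a formula expected by P\'al. He proved that formula for ordinary elliptic surfaces when $p\nmid\#\operatorname{Pic}^0(C)(\F_q)$ \cite[Theorem 1.3]{Pal}.

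\begin{proposition}\label{manin}
We have $\nu(c)\geq f(d+g-1)$ and
\[\nu(c)\geq f(d+g-1)+\nu(n_\infty(E))-\nu(n_\infty(E_0))-\kappa.\]
\end{proposition}

Let $\epsilon\in\{0,1\}$. By Grunwald--Wang, choose a cyclic extension $F/K$ of degree $5$, ramified at a non-empty set $\Sigma_0$ of good ordinary places. We require all places in $S$ or dividing $N$ to be inert, except that $\infty$ splits if $\epsilon=1$.

The \emph{new part} of a $\Z_2[\Gal(F/K)]$-module is the kernel of the norm. If it is killed by $2$, it is a vector space over $\kk=\F_{16}$. Above a non-split place, valuations, unramified quadratic characters and $2$-parts of component groups have zero new part.

\begin{lemma}\label{tower}
There is a $\Z_2$-extension $\bigcup K_l$ of $K$, with $F_l=FK_l$, such that the new part of $\Sel_2(E_{\epsilon\kappa}/F_l)$ has bounded order. It is totally ramified on $\Sigma_0$, and ramified only at finitely many good ordinary places. All bad or ramified places are finitely decomposed, except that $\infty$ splits completely if $\epsilon=1$.
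\end{lemma}
\begin{proof}
All groups are replaced by their new parts, and dimensions are over $\kk$. As in Kolyvagin's method, we will choose a finite set $\Sigma_1$ of auxiliary places, good ordinary and split in $F$. We will also choose characters $\chi_v\colon K_v^\times/2\to\F_2$ for $v\in\Sigma_1$, with $\chi_v(b)=1$. Since $F^\times/2$ injects into $K_v^\times/2$, the $\kk$-linear map
\[\chi_*\colon u\longmapsto(\chi_w(u))_{w\mid\Sigma_1}\in\kk^{\Sigma_1}\]
can be prescribed on any given finite subspace of $F^\times/2$.

Put $\Sigma=\Sigma_0\cup\Sigma_1$. By strong approximation there is $z\in K$, regular outside $\Sigma$, whose Artin--Schreier character $\chi$ has these components and is ramified on $\Sigma_0$. We can also make $\chi$ inert on $S$ and $N$, except that $z(\infty)=0$ if $\epsilon=1$. The Witt vector $(z,0,0,\dots)$ defines the tower. Let $\gamma$ generate its Galois group. By Lang's theorem, the Kummer conditions outside $\Sigma$ descend in the tower.

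\emph{Case 1: $\epsilon\kappa=0$.} Let $\Sel_{\Fr}$ and $\Sel_V$ be the Selmer groups over $F$ of the two isogenies between $E_0$ and $E_1$. Global duality and \eqref{haar}, over $F$ and over $K$, give
\[\dim\Sel_V-\dim\Sel_{\Fr}=f(d_1-d_0)-\epsilon\geq0.\]
By Chebotarev's theorem, choose $\Sigma_1$ so that evaluation on Frobenius elements is an isomorphism $\Sel_V\to\kk^{\Sigma_1}$. Let $\chi_*$ map $\Sel_{\Fr}$ isomorphically onto a coordinate subspace.

Let $R_l$ be the group of pairs $(x,(u_w)_{w\mid\Sigma})$, where $x\in H^1(F_l,E_0[2])$ satisfies the Kummer conditions outside $\Sigma$, and $u_w\in F_{l,w}^\times/2$ lifts $x_w$. A subgroup of bounded index in $\Sel_2(E_0/F_l)$ lifts to $R_l$. By \eqref{flat}, $R_j$ is the subgroup of $R_l$ fixed by $\gamma^{2^j}$. Since $(\gamma-1)^2=\gamma^2-1$, we get $R_l=R_0$ for all $l$ once $1+\gamma$ kills $R_1$.

So let $(x,(u_w))=(1+\gamma)(x',(u'_w))\in R_0$. The image of $x$ in $\Sel_V$ is trivial above $\Sigma_1$, hence zero. Thus $x$ comes from some $u\in F^\times/2$. Reciprocity against $\Sel_V$ shows that $u$ has even valuation above $\Sigma_1$, so $u\in\Sel_{\Fr}$. Write $u_w=ub^{i_w}$. Since $u_w$ is a local norm, $i_w=\chi_w(u)$ above $\Sigma_1$. Above $\Sigma_0$ we have $i_w=0$, because we are in the new part.

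Represent $x'$ by $\xi\in F_s^\times/2$. Then $\sigma\xi/\xi=u^{\chi(\sigma)}b^{\delta(\sigma)}$ for a character $\delta$ of $\Gal(F_s/F)$. Its restriction to $F_1$ is the image of $x'$, so its new part satisfies the Kummer conditions outside $\Sigma$. Computing locally with $\xi=u'_w$ gives $\delta_w=i_w\chi_w$ above $\Sigma$. Reciprocity now gives
\[\sum_{w\mid\Sigma_1}\chi_w(u)\chi_w(y)=0\qquad\text{for all }y\in\Sel_{\Fr}.\]
By the choice of $\chi_*$, this forces $u=1$. Then all $i_w$ vanish, as required.

\emph{Case 2: $\epsilon=1$ and $\kappa>0$.} Now $E_\kappa[2]=\mu_2\times\Z/2$, so Selmer classes are pairs $(u,\delta)$. For $w$ above $S$, apply \eqref{haar} to $E_\kappa\to E_{\kappa-1}$. With local duality, it shows that the local Kummer image of $E_\kappa$ is the graph of a map $u\mapsto\delta_w(u)$, defined on all of the new part of $F_{l,w}^\times/2$. Put
\[\beta_l(u,u')=\sum_{w\mid S}[\delta_w(u),u')_w.\]
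Since $d_{\kappa+1}>d_\kappa$, \eqref{haar} shows that $\beta_0\neq0$. It is the trace of a form that is sesquilinear for the non-trivial involution of $\kk$. So, by weak approximation, there is $y\in F^\times/2$ such that $\beta_0$ is non-degenerate on the line $\kk y$.

Let $U_l\subset F_l^\times/2$ consist of the classes with even valuation outside $\Sigma\cup\{\infty\}$. Take $\Sigma_1$ so large that $y\in U_0$ and that its places generate the new $2$-part of the class group. By the unit theorem, $\dim U_0=\#\Sigma_1+1$ and $\dim U_l\geq2^l$. Choose $\chi_*$ with kernel $\kk y$ on $U_0$.

The union of the $U_l$ is a cofinitely generated $\kk[[\gamma-1]]$-module, and $U_l$ is the kernel of $(\gamma-1)^{2^l}$. Its corank is positive, and equals the dimension of the space of universal norms in $U_0$. Norms are killed by $\chi_*$. Hence the corank is $1$, $y$ is the norm of some $y_l\in U_l$, and $\dim U_l=2^l+O(1)$. In particular, the $(\Sigma\cup\{\infty\})$-class groups have bounded $2$-rank.

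The element $y_l$ generates a free $\kk[\Gal(F_l/F)]$-module with socle $\kk y$. By the projection formula, this module meets the left kernel of $\beta_l|_{U_l}$ trivially. So that kernel has bounded order.

The Selmer classes $(u,\delta)$ with $\delta$ trivial above $\Sigma$ form a subgroup of bounded index. For these, reciprocity puts $u$ in the left kernel. If $u=1$, then $\delta$ is a character of the above class group. So the Selmer group is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{manin}]
Let $E^l/K_{l-1}$ be the quadratic twist of $E_{\epsilon\kappa}$ by $K_l$. Let $B_l$ be the kernel of the trace $\operatorname{Res}_{F_{l-1}/K_{l-1}}E^l\to E^l$. The group $\Sel_2(B_l)$ injects into the group of Lemma \ref{tower}. Also, $\Sel_{2^\infty}(B_l)$ is a module over $\Z_2[\zeta_{2^l}]$, which acts on $\operatorname{Res}_{K_{l-1}/K}B_l$. The ramification index of this ring tends to infinity. So for large $l$, $\Sel_{2^\infty}(B_l)$ is killed by $2$ and has bounded order.

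Kato and Trihan \cite{KT} proved the Birch and Swinnerton-Dyer formula for any abelian variety over a function field whose Tate--Shafarevich group has one finite primary part. We apply it to $B_l$. Here $L(B_l,1)=\prod L(E,\chi,1)$, over the $2^{l+1}$ faithful characters $\chi$ of $\Gal(F_l/K)$. The Tamagawa product has valuation $2^{l+1}\epsilon\,\nu(n_\infty(E_\kappa))+O(1)$.

By Tate's algorithm, a quadratic twist of conductor exponent $2e$ at a good ordinary place has $s_v=e$. Riemann--Hurwitz and the conductor--discriminant formula then show that the N\'eron Lie algebra of $B_l$ has Euler characteristic $-\sum_\chi(d+g-1+\frac12\deg\f_\chi)$. Since $\tau(\chi)\tau(\bar\chi)=\pm q^{\deg\f_\chi}$, we get
\[2^{-l-1}\nu\Bigl(\prod_\chi\tau(\chi)L(E,\chi,1)\Bigr)\leq-f(d+g-1)+\epsilon\bigl(\nu(n_\infty(E_0))+\kappa\bigr)+o(1).\]
By Lemma \ref{symbols}, the left side is at least $\epsilon\,\nu(n_\infty(E))-\nu(c)$. Let $l\to\infty$, with $\epsilon=0$ and with $\epsilon=1$.
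\end{proof}

\subsection{The Symmetric Square}
For $v\in S$ put $k_v=\max(0,-\ord_vb)$, and choose an integer $e_v\geq1$ with $k_v\leq6e_v$. The choice $e_v=2s_v$ is always possible. Let $J_v\subset K_v$ be the set of elements with a pole of order at most $2\lfloor e_v/2\rfloor$.

Call a point of $E_0(K_v)$ \emph{admissible} if its class in \eqref{flat} has a representative with $\delta\in J_v$, and at least one of the following holds:
\[P_v=1,\qquad\res_v(J_v\theta)\neq0,\qquad\res_v\eta=0.\]
The admissible points form a subgroup containing $2E_0(K_v)$. Let $2^{\ell_v}$ be its index.

\begin{proposition}\label{sym}
We have
\[\nu(L(q^{-1}))\geq r+\nu(n_\infty(E_0))-f(g-1)-\sum_{v\in S}(f_ve_v+\ell_v).\]
\end{proposition}

At a good ordinary place, the Frobenius trace of $E_0$ is the Kloosterman sum $\Kl_2(b)$, up to sign. Carlitz's identity $\Kl_3=\Kl_2^2-|v|$ (see the appendix of \cite{XZ}) identifies the symmetric square with the pull-back of $\Kl_3$ by $b$. We need an integral form of Dwork's construction of the latter.

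\begin{lemma}\label{crystal}
Regard $b$ as a variable. On the free $\Z_2\langle b\rangle$-module with basis $\e_0,\e_1,\e_2$, there are a connection $\nabla=d+\mathsf N\,db/b$ and a horizontal map $\mathsf A$ to its pull-back by $b\mapsto b^2$, whose traces at Teichm\"uller points are the sums $\Kl_3$. They satisfy
\[\mathsf N\equiv\mathsf N_0\bmod 8b\,\Z_2\langle8b\rangle,\qquad
\mathsf A\equiv\mathsf U\diag(1,2,4)\bmod 8b\,\Z_2[[2b]].\]
Here $\mathsf N_0\colon\e_0\mapsto\e_1\mapsto\e_2\mapsto0$, and $\mathsf U\equiv1\pmod2$ is lower unipotent. After pull-back to a formal curve, $\mathsf A$ has the same shape, with regular functions as coefficients, for any Frobenius lift with $\sigma(b)=b^2(1+2z)$ and $z$ regular.
\end{lemma}
\begin{proof}
Let $\gamma\in2\Z_2^\times$ be a zero of $\sum x^{2^i}/2^i$, and put $\gamma_i=\sum_{j\leq i}\gamma^{2^j}/2^j$. Then $\nu(\gamma_i)=2^{i+1}-i-1$. So $H(X)=\sum2^i\gamma_i(X/\gamma)^{2^i}$ lies in $X+2X^2\Z_2\langle X\rangle$.

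Dwork's complex \cite{AS} for $x_1+x_2+x_3$ on $x_1x_2x_3=b$ is the Koszul complex of $D_1-D_3$ and $D_2-D_3$ on $\Z_2\langle X_1,X_2,X_3\rangle$. Here $X_i=\gamma x_i$ and $D_i=X_i\partial/\partial X_i+H(X_i)$. It is linear over $\Z_2\langle\beta\rangle$, where $\beta=X_1X_2X_3=\gamma^3b$.

Modulo $2$, the leading terms $X_1-X_3$ and $X_2-X_3$ form a regular sequence. So the only cohomology is the cokernel, and it is free with basis $1,H(X_1),H(X_1)H(X_2)$. Each $D_i$ induces $\nabla_{b\,d/db}$. Since $\beta$ divides $H(X_1)H(X_2)H(X_3)$, the claim on $\mathsf N$ follows.

The map $\mathsf A$ first multiplies by the three Artin--Hasse series of the $X_i$. For exponents with $i_1i_2i_3=0$, it then sends
\[\beta^nX_1^{2i_1}X_2^{2i_2}X_3^{2i_3}\longmapsto\beta^n\gamma^{i_1+i_2+i_3}X_1^{i_1}X_2^{i_2}X_3^{i_3},\]
and it kills the other monomials. Its traces are given by Dwork's trace formula. In the target, $X_1X_2X_3=\beta':=\gamma^3b^2$. So the non-constant terms of $\mathsf A$ lie in $(\beta,2\beta')\Z_2[[\beta,\beta']]\subset8b\Z_2[[2b]]$. At $b=0$ we have $\mathsf A\e_0\in\e_0+2\Z_2\e_1+2\Z_2\e_2$ and $\mathsf A\mathsf N_0=2\mathsf N_0\mathsf A$. This gives the constant term.

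Changing the Frobenius lift multiplies $\mathsf A$ by the Taylor series $\sum(2z)^n\binom{\nabla}{n}$, evaluated at $b^2$. This converges $(2,\beta')$-adically. Since $2^n/n!$ is even for $n\geq1$, it is congruent to $(1+2z)^{\mathsf N_0}$ modulo $2\beta'$, and to $1$ modulo $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sym}]
\emph{Step 1: an integral complex.} Let $N_1$ be the sum of the multiplicative places, and let $U=C-(S\cup N_1)$. Lift $C$ and these places to $W(\F_q)$, with local parameters $t$. Cover $C$ by $U$ and $C-\{x_0\}$, where $x_0\in U$. On each formal chart choose a lift of $b$ with the lifted divisor, and a Frobenius lift $\sigma$ with each $\sigma(t)/t^2$ a unit.

The pull-backs of the module in Lemma \ref{crystal} are glued by a Taylor isomorphism congruent to $1$ modulo $2$. The operator $\Psi=\Tr_\sigma\circ\mathsf A$ acts on the de Rham complex of each chart. On the overlap, the two operators differ by the transpose of the usual homotopy between Frobenius lifts. This homotopy is $\mathsf A$ followed by an operator divisible by $2$. We use it to let $\Psi$ act on the \v Cech complex.

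Write $\psi=\Tr_\sigma/2$ on functions and $\psi=\Tr_\sigma$ on forms. Modulo $2$, we have $\psi(z^2)=z$ on functions and $\psi=\Car$ on forms.

Near $v\in S$, let $O_D=t^{1-D}\mathcal O$ be the functions with a pole of order less than $D$. Then $\psi(O_{2D})\subset O_D$, and likewise for $O_D\,dt/t$. With $e=e_v$, let $\mathcal B$ be the $2$-adic completion of
\[\sum_{j\geq0}2^jO_{D_j},\qquad D_0=2e,\quad D_1=4e,\quad D_j=(6j-4)e\quad(j\geq2).\]
For $n\geq1$ and $j\geq0$ we have
\[D_{j+1}/2\leq D_j,\qquad D_j/2+3ne\leq D_{j+n},\qquad D_j+6ne\leq D_{j+3n-1}.\]
Since $k_v\leq6e$, these say respectively that
\begin{itemize}
\item $\psi$ maps the terms of $\mathcal B$ with $j\geq1$ into $2\mathcal B$;
\item the error term of $\mathsf A$, followed by $\psi$, maps $\mathcal B$ into $4\mathcal B$;
\item the error term of $\mathsf N$ maps $\mathcal B$ into $2\mathcal B$.
\end{itemize}

Let $\X=[\X^0\to\X^1]$ be the de Rham complex with logarithmic poles on $N_1$, and with terms $\mathcal B^3$ and $\mathcal B^3dt/t$ near $S$. Put
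\[\Y^0=\X^0,\qquad\Y^1=\X^1+\tfrac12\,\Omega^1\bigl(N_1+\textstyle\sum e_vv\bigr)\e_0.\]
By the estimates, $\alpha=1-\Psi/2$ maps $\X$ to $\Y$. Let $\G$ be its mapping fibre, with terms $\X^0$, $\X^1\oplus\Y^0$ and $\Y^1$. Modulo $2$, on sections with poles in $O_{D_0}$, we have
\begin{equation}\label{mod2}
\begin{gathered}
\alpha(z_0,z_1,z_2)=(z_0-\psi z_0,z_1,z_2),\qquad\nabla(z\e_0)=dz\,\e_0+z\theta\e_1,\\
\alpha(\eta\e_1)=(1-\Car)\eta\,\e_1,\qquad\alpha(\eta\e_2)=\eta\e_2.
\end{gathered}
\end{equation}
At the generic point, the $\e_0$-component of $\alpha(\eta\e_0)$ is $\frac12\Car\eta$.

\emph{Step 2: vanishing.} A class in $H^0(C,\G/2)$ is fixed by $\Psi/2$, so its poles lie in $O_{D_0}$. By \eqref{mod2} it satisfies $z_1=z_2=z_0\theta=0$. Hence $H^0(C,\G/2)=0$.

At the generic point, the images of $\alpha$ and $\nabla$ span $\Y^1/2$, because $\Car$ is surjective and $\theta\neq0$. So the top cohomology sheaf of $\G/2$ is a sum of skyscrapers. Therefore $H^3(C,\G/2)=0$, and $H^3(C,\G)=0$ by completeness. This argument applies equally to the subcomplexes below, which have the same generic stalk.

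\emph{Step 3: the determinant.} Allow a large pole at $x_0$, and take the fibre of the map to polar parts. This represents $R\Gamma(C,\X)$ by a bounded complex of complete flat $\Z_2$-modules. The operator $\Psi$ factors through lattices whose poles grow half as fast, so it is represented by a compact chain map.

Rationally, $\X$ is the logarithmic de Rham complex on the complement of small discs around $S$. Since $\Psi$ enlarges the annuli of convergence, its generalized eigenspaces in cohomology for non-zero eigenvalues do not change when the discs grow. The residues on $N_1$ are nilpotent. So these eigenspaces are those of the rigid cohomology of $U$ \cite{BC}. By the trace formula \cite{ELS}, the alternating product of the determinants of $1-T\Psi^f$ is $L(T)\prod_{v\notin U}P_v(T)$.

For $v\in S$, let $H_v$ be the finite-dimensional first de Rham cohomology over the Robba ring at $v$. Then $\det(1-T\Psi^f\mid H_v)=P_v(T)$. To see this, twist by a character trivial at $v$ and highly ramified at the other missing places. In both the $\ell$-adic and the $2$-adic theory, the local factor at $v$ is then the part of weight less than $3$ of the $L$-function on $U$ \cite{De,Cr,Ke}.

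Let $\Lambda\subset\Lambda'$ be the lattices in $\bigoplus_{v\in S}H_v$ which are the images of the stalks of $\X^1$ and $\Y^1$. Let $\G^\flat$ be the kernel of the map from $\G$ to $[\alpha\colon\Lambda\to\Lambda']$, placed in degrees $1$ and $2$. The alternating determinant of $\alpha$ over $\Q_2$ attached to $\G^\flat$ is
\[L(q^{-1})\prod_{v\mid N_1}(1-|v|^{-1})\neq0.\]
By Step 2, $H^0$ and $H^3$ of $\G^\flat$ vanish and $H^1$ is torsion-free. As the determinant is non-zero, $H^1=0$ and $H^2$ is finite.

The valuation of the determinant is the Euler characteristic of $\G^\flat$ minus the index of the source of $\alpha$ in its target. This holds term by term when $\alpha$ is rationally invertible on each term, and one reduces to that case by multiplying $\Psi$ by a unit close to $1$. By Riemann--Roch for $\Y^1/\X^1$, the index is
\[f(g-1+\deg N_1)+\textstyle\sum f_ve_v-\len(\Lambda'/\Lambda).\]
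Thus
\begin{equation}\label{euler}
\nu(L(q^{-1}))=\len H^2(\G^\flat)+\len(\Lambda'/\Lambda)-f(g-1)-\textstyle\sum f_ve_v.
\end{equation}

\emph{Step 4: the place $\infty$.} Define $\widetilde\G\subset\G^\flat$ by requiring the $\e_0$-coordinate at $\infty$ to vanish for functions, and to have no residue for forms. The quotient is quasi-isomorphic to the complex given by $1-\sigma^{-1}$ on the Witt vectors of the residue field. This has $H^0=H^1=\Z_2$. Hence $H^1(\widetilde\G)=\Z_2$, and there is an exact sequence
\[0\to\Z_2\to H^2(\widetilde\G)\to H^2(\G^\flat)\to0.\]

The trace of the residue at $\infty$ of the $\e_1$-coordinate kills the images of $\alpha$ and $\nabla$ in $\widetilde\G$. So it defines a map $H^2(\widetilde\G)\to\Z_2$. This map is surjective, because the subcomplex on which the trace vanishes has $H^3=0$ by Step 2. On the subgroup $\Z_2$ it is multiplication by $\pm\ord_\infty b=\pm n_\infty(E_0)$. Therefore
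\begin{equation}\label{tam}
\len H^2(\G^\flat)=\nu(n_\infty(E_0))+\len H^2(\widetilde\G)_{\rm tors}\geq\nu(n_\infty(E_0))+\dim H^1(\widetilde\G/2)-1.
\end{equation}

\emph{Step 5: rational points.} Take a point of $E_0(K)$ which is admissible on $S$. On each chart, its class has a representative $(\delta,\eta)$ with $\delta$ regular outside $S$ and $\delta\in J_v$ on $S$. Then $\eta$ is regular on $U$, logarithmic on $N_1$, and lies in $O_{D_0}dt/t$ on $S$. Also $d\delta\,\e_0=0$ in $\Y^1/2$.

By \eqref{mod2}, $(\eta\e_1,\delta\e_0)$ is a $1$-cocycle of $\G/2$. On the overlap, the two cocycles differ by the coboundary of some $z^2\e_0$. The homotopy contributes nothing, since $\mathsf A\e_1\equiv0\pmod2$. By \eqref{mod2}, the only generic coboundaries of this shape are those of the sections $z^2\e_0$. So by \eqref{flat} we obtain a subspace of $H^1(\G/2)$ of dimension at least $r-\sum\ell_v$.

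We claim that its image in $\Lambda/2$ has dimension at most $\len(\Lambda'/\Lambda)$. At each $v\in S$ with $P_v\neq1$, we extend $(\delta,\eta)$ to a solution of
\[(1-T\Car)\eta_T=\delta_T\theta\]
in power series in $T-1$, with the same bounds on poles. We solve recursively, using that the image of $1-\Car$ is the kernel of $\Tr\res_v$. If $\res_v(J_v\theta)\neq0$, we remove each obstruction by choosing the next coefficient of $\delta_T$. Otherwise $\res_v\eta=0$, and $1-\Car$ is surjective on forms without residue.

So the image lies in the specialization at $T=1$ of the kernel of
\[1-T\Psi/2\colon(\Lambda/2)[[T-1]]\to(\Lambda'/2)[[T-1]].\]
This is a matrix of polynomials in $T$. Its generic nullity is at most its nullity at $T=0$, which is $\len(\Lambda'/\Lambda)$. This proves the claim.

The classes with zero image lift to $H^1(\G^\flat/2)$. They lift further to $H^1(\widetilde\G/2)$, because the class of $\delta$ is trivial at $\infty$. The map $H^1(\widetilde\G/2)\to H^1(\G^\flat/2)$ has kernel $\F_2$. Hence
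\[\dim H^1(\widetilde\G/2)\geq r+1-\textstyle\sum\ell_v-\len(\Lambda'/\Lambda).\]
Combine this with \eqref{euler} and \eqref{tam}.
\end{proof}

\subsection{Local Estimates}
For $v\in S$, put $\rho_v=0$ if the reduction is good, and otherwise put
\[\rho_v=\ord_vN-\tfrac12\ord_vN'+\nu(P_v(q^{-2}))/f_v.\]
Combine Lemma \ref{degree}, \eqref{fe}, Proposition \ref{sym} and the sum of the two bounds of Proposition \ref{manin}. The result is
\begin{equation}\label{final}
\nu(m)\geq r-\kappa+\sum_{v\in S}G_v,\qquad G_v=f_v(2s_v-e_v+\rho_v)-\ell_v.
\end{equation}
Let $w_v$ and $w'_v$ now denote the Swan conductors of $E_0$ and of its symmetric square.

\begin{lemma}\label{local}
Let $v\in S$.
\begin{enumerate}
\item If $w_v=0$, then $\rho_v=0$ and $\#\Phi_v$ is odd. Otherwise $\rho_v\geq1$. This is strict if $E_0$ is potentially ordinary, or if $w_v\geq2$ and $12\nmid k_v$.
\item If $e_v=2s_v$, then $\ell_v\leq\min(1,\dim\Phi_v/2)$, and so $G_v\geq0$.
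\item If $\kappa>0$, then $\ell_v\leq\dim\Phi_v/2\leq2$ for every choice of $e_v$.
\item Suppose $k_v\in\{1,2\}$. Then $\rho_v=w_v$. If the Artin--Schreier class of $a$ is unramified, then $s_v=w_v=1$ and $\ell_v=0$. If its reduced pole order is $j\geq1$, then $w_v=2j\geq4s_v-2$ and $\ell_v\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The case of good reduction is clear. Suppose that $E_0$ is a ramified quadratic twist of a semi-stable curve. Then $\ord_vN\geq4$, and the Euler factors give $\rho_v\geq\ord_vN-3$. In the ordinary case one factor of $P_v(q^{-2})$ is $1$ minus a $2$-adic unit of $\Z_2$, so the inequality is strict.

Otherwise inertia acts through a finite non-central subgroup of $SL_2$. Its invariants in the symmetric square have dimension $i\leq1$, with Frobenius eigenvalue $\pm|v|$. Hence
\[\rho_v=(1-i)/2+w_v-w'_v/2.\]
In the tame case the type is $IV$ or $IV^*$, and $i=1$. In the wild case the last ramification group is $\{\pm1\}$, so $w'_v<(3-i)w_v/2$. Also $w_v$ is even if $i=1$. The assertions follow.

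(2) In a minimal equation, $\delta\equiv(X+a_2)/a_1^2$. If $X$ is not integral, then $X+a_2$ differs from $(Y/X)^2+a_1Y/X$ by an integral element. So every point has a representative with $\delta\in J_v$.

Suppose that $\res_v(J_v\theta)=0$. Then $\res_v\eta$ is well defined and lies in $\F_2$, also over unramified extensions. A point on the identity component is the trace of such a point from the unramified quadratic extension. Its residue is therefore $0$.

(3) Here $V\colon E_1\to E_0$ is \'etale on N\'eron models. So points on the identity component have unramified $\delta$. They are admissible by the argument in (2).

(4) At infinity, $\Kl_2$ and $\Kl_3$ have all breaks equal to $1/2$ and $1/3$ respectively \cite{Ka}. A separable extension of degree at most $2$ does not change breaks smaller than $1$. Hence $P_v=1$ and $w'_v=1$, while $w_v=1$ or $w_v=2j$. Scaling the equation gives $s_v=1$ or $s_v\leq(j+1)/2$ respectively. Since $\delta\equiv x+a\equiv b/x^2$, modulo unramified classes $\delta$ is $a$ if $x$ is integral, and $0$ otherwise.
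\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $p=2$]
If $\kappa=0$, take $e_v=2s_v$ everywhere and use \eqref{final} with Lemma \ref{local}(2).

Let $\kappa>0$. Take $e_v=\lceil k_v/6\rceil$ at the poles of $b$, and $e_v=2s_v$ elsewhere. Since $\nu(m)$ is an integer, it suffices to show that $\sum G_v>\kappa-1$.

Let $v$ be a pole of $b$, and drop the subscript. The curves $E_0$ and $E_\kappa$ have the same $s$ but different discriminant valuations, so the reduction is additive. An additive discriminant has valuation at least $4$ in characteristic $2$. Thus
\[2^\kappa k\leq12s-4.\]

\emph{Suppose $k\geq3$ and $s\geq2$.} Lemma \ref{local} gives $G\geq2s-e-1$. If $\kappa=1$, then $e\leq s$ and $G\geq1$. If $\kappa\geq2$, then $e\leq\lceil s/2\rceil$ and $G\geq s\geq\kappa$.

\emph{Suppose $k\geq3$ and $s=1$.} Then $\kappa=1$, $k\leq4$ and $G\geq1+\rho-\ell$. This is positive if $w\neq1$. If $w=1$, then $k=4$, because $k=3$ would give $w'=3$. Ogg's formula then gives type $I_1^*$. So $\Phi$ is cyclic and $G\geq1$.

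\emph{Suppose $k\leq2$.} Lemma \ref{local}(4) gives $G\geq6s-4$. It also gives $G\geq4$ if $f_v>1$ or $j>1$. Hence $G\geq\kappa$, unless $k=s=f_v=1$, $\kappa=3$ and $a$ has at most a simple pole. In that case $G\geq2$.

It remains to treat this last case when $v$ is the only pole of $b$. Then $K=\F_2(b)$, and $\infty$ is the zero of $b$. Any other additive place is potentially ordinary, and contributes a positive term. So we may assume $a=0$ or $a=b$. The conductors of these two curves have degrees $4$ and $5$. Counting points at $b=0,1$ shows that their $L$-polynomials are $1$ and $1+2T$. Both have rank $0$. So $\nu(m)\geq r$ in all cases.
\end{proof}

\section{A Counterexample of Level One}
\begin{proof}[Proof of Theorem \ref{counter}]
Choose $\delta\in\F_q^\times$ such that neither $\delta$ nor $2\delta$ is a cube. The curve $W^2=Z^3-1$ and its quadratic twist have orders divisible by $4$, with sum $2(q+1)\equiv4\pmod8$. So we can choose $\lambda\in\F_q^\times$ such that
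\[C_1\colon 2\delta\lambda^{-1}W^2=Z^3-1\]
has $\#C_1(\F_q)\equiv4\pmod8$. Define
\[C\colon x^3=y^2-\delta^2,\quad y=\lambda w^2+\delta,\qquad\qquad E\colon\lambda Y^2=X^3-3xX+2y.\]
The curve $C$ has genus $2$ and one point $\infty$ above $w=\infty$. There $w,x,y$ have poles of orders $3,4,6$.

The cubic defining $E$ has discriminant $-108\delta^2$, a constant square. So $E$ has good reduction away from $\infty$. At $\infty$ it has multiplicative reduction with $n_\infty=12$. The reduction is split, because $-c_6=1728\lambda^3y$ is a square in $K_\infty$.

The point
\[(X,Y)=\bigl((y+\delta)/x,\ 2\delta/(\lambda w)\bigr)\]
lies in the formal group at the place $w=0$. Since $j(E)$ is not a $p$-th power, $E(K)$ has no $p$-torsion. So this point has infinite order.

With $z=x/w$, the curve $C$ becomes $W^2=z^6-8\lambda^3\delta$. Its Jacobian is isogenous to the product of $W^2=Z^3-8\lambda^3\delta$ and $W^2=1-8\lambda^3\delta Z^3$. Neither has rational $2$-torsion, so $h$ is odd.

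The field $K(E[2])$ corresponds to the cyclic cubic cover $C'\to C$ given by $u_1^3=y-\delta$, $u_2^3=y+\delta$, $u_1u_2=x$. It is unramified and split at $\infty$. The curve $C'$ is a $(\Z/3)^2$-cover of the $w$-line. Its four intermediate quotients are a rational curve, $C$, $C_1$, and the curve $\lambda w^2=u_2^3-2\delta$, which has odd order. So the numerator $P(T)$ of the zeta function of $C'$ satisfies $P(1)\equiv4\pmod8$.

At a good place, put $T_v=T^{\deg v}$. Then
\[P_v(T)=(1-|v|T_v)\bigl(1-(a_v^2-2|v|)T_v+|v|^2T_v^2\bigr).\]
If $v$ is inert in $C'$, then $a_v$ is odd and $P_v\equiv1-T_v^3\pmod8$. If $v$ splits, then $a_v\equiv2\pmod4$ and $P_v\equiv(1-T_v)^3\pmod8$. Since $P_\infty=1-T$, we get $L(T)\equiv P(T)\pmod8$. Hence $\nu(L(q^{-2}))=2$.

As $E[2]$ is irreducible, every curve in the isogeny class is related to $E$ by an isogeny of odd degree. So we may take $\pi$ to come from the optimal quotient of the Jacobian $J$ of $X_0(1)$. Lemma \ref{degree} gives $\nu(m)=2\nu(c)$. It remains to show that $\varphi$ is not divisible by $2$, for then $c$ is odd. We follow Gekeler's argument, as presented in \cite[\S3]{PR}.

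Let $\Lambda$ be the character group of the torus uniformizing $J$ at $\infty$. It consists of the cuspidal harmonic cochains whose value on each edge $e$ is divisible by $w(e)$. At the prime $2$ this condition is automatic for integral cochains. Indeed, since $\deg\infty=1$, the prime-to-$p$ part of $w(e)$ is $1$ or $q-1$. In the second case, a split torus $\F_q^\times$ fixes a geodesic through $e$ joining two cusps, and it permutes the adjacent edges freely. A cuspidal harmonic cochain is then constant modulo $q-1$ along this geodesic, hence zero modulo $q-1$.

Let $\mathbb T\subset\operatorname{End}(J)$ be the Hecke algebra, including the central operators. A cusp form whose Fourier coefficients are all even is itself even. So the first coefficient gives a perfect pairing between $\mathbb T\otimes\Z_2$ and $\Lambda\otimes\Z_2$. Hence $\mathbb T\otimes\Z_2$ is saturated in $\operatorname{End}(\Lambda\otimes\Z_2)$.

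The endomorphism $\pi^*\pi_*$ lies in $\mathbb T\otimes\Q$ and maps $\Lambda$ into $\Z\varphi$. If $\varphi$ were even, $\pi^*\pi_*$ would lie in $2\mathbb T\otimes\Z_2$, and so would kill $J[2]$. This is impossible, because $\pi^*$ is injective and $\pi_*$ is surjective on $2$-torsion. Hence $m$ is odd, and so is $m_E$.
\end{proof}

\end{document}
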